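\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\title{Anticanonical volumes of Fano varieties with given Cartier index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{question}[thm]{Question}
\newtheorem{exmp}[thm]{Example}

\begin{document}
\begin{abstract}
Let $(X,\Theta)$ be a projective klt pair of dimension $n$, and let $r\ge 2$ be an integer such that $L=-r(K_X+\Theta)$ is Cartier, nef and big. We prove $L^n\le r^{2^{n+5}}$. This makes Batyrev's boundedness conjecture effective in every dimension. In particular, Gorenstein canonical Fano $n$-folds have degree at most $2^{2^{n+5}}$. Toric examples show that both bounds are optimal up to an absolute factor in the exponent.
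\end{abstract}
\maketitle

\section{\bf Introduction}
All varieties in this paper are complex. A projective klt pair $(X,\Theta)$ is called {\it weak Fano} if $-(K_X+\Theta)$ is nef and big. Its basic numerical invariant is the volume $(-(K_X+\Theta))^n$, where $n=\dim X$. This number is unbounded already for surfaces, so one has to restrict the singularities. Batyrev's conjecture asserts that klt Fano varieties form a bounded family once the dimension and the Cartier index of $K_X$ are fixed. It was proved by Hacon, McKernan and Xu \cite{HMX}, and Birkar \cite{Bi1} extended it to $\epsilon$-lc Fano varieties. These theorems do not give the size of the bound.

Denote by $V(n,r)$ the supremum of $(-r(K_X+\Theta))^n$ over all weak Fano pairs of dimension $n$ with $r(K_X+\Theta)$ Cartier. Let $s_1=2$, $s_{k+1}=s_1\cdots s_k+1$ be the Sylvester sequence.

\begin{question}\label{Q}
(1) Can one bound $V(n,r)$ explicitly, and what is the order of growth of $\log V(n,r)$ in $n$ and $r$?

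(2) (Nill \cite{Ni}) Is $2(s_n-1)^2$ the largest degree of a Gorenstein canonical Fano $n$-fold for $n\ge 3$?
\end{question}

Prokhorov \cite{Pr} answered \ref{Q}(2) for $n=3$. The answer is also positive for toric varieties (Balletti, Kasprzyk and Nill \cite{BKN}) and for $\QQ$-factorial 4-folds of Picard number one (Bie and Yu \cite{BY}). Concerning \ref{Q}(1), Ran and Clemens \cite{RC} treated the case of Picard number one, and Birkar \cite{Bi2} gave an explicit bound for canonical Fano 4-folds. Bie, Du and Yu \cite{BDY} obtained sharp polynomial bounds in $1/\epsilon$ for $\epsilon$-lc Fano varieties, with a factor depending on the dimension. For smooth Fano $n$-folds of any Picard number, the method of Koll\'ar, Miyaoka and Mori gives a bound whose logarithm has order $2^nn^2\log n$ (see \cite{KMM} and \cite[Chapter 5]{De}). I know of no explicit bound for singular varieties of arbitrary dimension and Picard number. Here we answer \ref{Q}(1).

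\begin{thm}\label{Main}
Let $(X,\Theta)$ be a weak Fano pair of dimension $n$.

(1) If $r\ge 2$ and $r(K_X+\Theta)$ is Cartier, then
$$(-r(K_X+\Theta))^n\le r^{2^{n+5}}.$$

(2) If $\Theta=0$ and $K_X$ is Cartier, then $(-K_X)^n\le 2^{2^{n+5}}$.
\end{thm}

Part (2) improves the order of the classical bound even for smooth $X$. It does not reach the exact constant in \ref{Q}(2). The standard examples below (cf. \cite{LZ, Ni}) show that only an absolute factor in the exponent is lost.

\begin{exmp}\label{E1}
Set $a_1=r+1$, $a_{k+1}=ra_1\cdots a_k+1$ and $T=ra_1\cdots a_{n-1}$. Then $\sum_{i<n}1/a_i=1/r-1/T$ and $T\ge r^{2^{n-1}}$. Take the lattice simplex with vertices $0,a_1e_1,\dots,a_{n-1}e_{n-1},2Te_n$. The point $(r,\dots,r)$ has lattice distance $r$ from every facet. So the simplex defines a toric Fano variety polarized by the Cartier divisor $-rK_X$, and
$$V(n,r)\ge(-rK_X)^n=2T^2/r\ge 2r^{2^n-1}.$$
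\end{exmp}

\begin{exmp}\label{E2}
For $r=1$ and $n\ge 2$, the same variety is Gorenstein and canonical, of degree $2(s_n-1)^2>2^{2^{n-1}}$.
\end{exmp}

The proof studies the Harder--Narasimhan filtrations of $T_X$ as the polarizing curve class varies. Several ideas in it come from earlier work. Ran and Clemens \cite{RC} bounded volumes by slopes of jet bundles. Jiang \cite{Ji} and Birkar \cite{Bi2} used log canonical thresholds on the fibres of a fibration; see also \cite{BDY}. Araujo and Druel \cite{AD1} observed that a foliation with positive anticanonical class cannot have klt log leaves. Fujino and Mori \cite{FM} bounded denominators by Betti numbers. The order $2^n$ comes from two further steps. One is a bound for thresholds which is almost linear in the degree (Proposition \ref{P:lct}). The other is a choice of curve class whose loss at each stage is independent of $n$ (Section 3).

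\section{\bf The general method}

\begin{setup}{\bf Brief review on pairs.}
For a pair $(F,B)$ and a divisorial valuation $v$, write $A(v)$ for the log discrepancy. We say {\it sub-klt} when all $A(v)$ are positive but $B$ need not be effective. Let $(F,B)$ be projective and klt of dimension $m$.

(2.1.1) (Nadel vanishing, \cite[\S 9.4]{La}) Let $D\ge 0$ be $\QQ$-Cartier, and let $\mathcal J$ be the ideal of germs $h$ with $v(h)>v(D)-A(v)$ for all $v$. If $N$ is Cartier and $N-(K_F+B+D)$ is ample, then $H^i(F,\OO(N)\otimes\mathcal J)=0$ for $i>0$.

(2.1.2) (\cite[Theorems 5.8, 5.9]{Ko}) Let $L$ be ample and Cartier. If a Cartier divisor $N$ satisfies $N\equiv K_F+B+aL$ with $a>m(m+3)/2$, then $|N|$ is free and separates points.

(2.1.3) (\cite[\S 1.6]{La}) Nef divisors $D,L$ on a $k$-dimensional projective variety satisfy $D^k\,(L^k)^{k-1}\le (D\cdot L^{k-1})^k$.
\end{setup}

\begin{setup}\label{S:aff}{\bf Brief review on affine varieties.}
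Let $V\subset\mathbb C^N$ be smooth and closed of pure dimension $k\ge1$. A general linear function has finitely many critical points on $V$. Denote their number by $\kappa(V)$. For a general affine hyperplane $H$, the pair $(V,V\cap H)$ is $(k-1)$-connected (\cite[Part II, \S 5.1]{GM}), and $\chi(V)-\chi(V\cap H)=(-1)^k\kappa(V)$ (\cite{STV}).

Let $V'\to V$ be finite \'etale of degree at most $r$, and let $H'$ be the preimage of $H$. Both $V'$ and $H'$ are affine. So $H_*(V',H')$ is concentrated in degree $k$, where it contains $H_k(V')$. Thus
$$b_k(V')\le r\,\kappa(V).\eqno(2.2.1)$$
This remains true for $k=0$ with $\kappa(V)=\#V$.
\end{setup}

We write $\varphi$ for Euler's function.

\begin{lem}\label{L:mon}
Let $W$ be a smooth projective $m$-fold, $W^\circ\subset W$ a dense Zariski open subset, $t:W\to\PP^1$ a non-constant morphism and $\omega\neq0$ a holomorphic $m$-form. Set
$$c=\inf_E\frac{\ord_E\omega+1}{\ord_Et},$$
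where $E$ runs over the prime divisors over $W$ with $\ord_Et>0$. Then $c$ is a positive rational number, and its denominator $N$ satisfies
$$\varphi(N)\le b_{m-1}(W^\circ\cap t^{-1}(\lambda))\quad\text{for general }\lambda.$$
\end{lem}
\begin{proof}
On any smooth model where $t^{-1}(0)$ has normal crossings, the infimum is attained by a component of this fibre. So $c\in\QQ_{>0}$.

Over a small punctured disc around $0$, let $\mathbb H=R^{m-1}t_*\QQ$. Let $\mathbb H'$ be the kernel of restriction to the fibres of $W^\circ$. It is a sub-variation of Hodge structures without $(m-1,0)$-part. A polarization gives a splitting $\mathbb H=\mathbb H'\oplus\mathbb H''$ over $\QQ$. The rank of $\mathbb H''$ is at most the Betti number in the statement.

Write $\omega=\frac{dt}{t}\wedge\sigma$, and take a semistable reduction $\tilde W\to\mathbb D$ with $t=\tau^e$. The direct image of $\omega_{\tilde W/\mathbb D}$ is the sub-bundle $F^{m-1}$ of the canonical extension of the pull-back of $\mathbb H''$ (see \cite{St}). The ratios defining $c$ do not change under finite covers. Hence the least order of $\sigma$ along a component of the central fibre of $\tilde W$ is $ec$. So $\tau^{-ec}\sigma$ is a section of the canonical extension which does not vanish at $0$.

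The deck transformation $\tau\mapsto \exp(2\pi i/e)\tau$ multiplies this section by $\exp(-2\pi ic)$. On the fibre at $0$ it acts as the semisimple part of the monodromy, or as its inverse. Thus a primitive $N$-th root of unity is a monodromy eigenvalue of $\mathbb H''$. Since $\mathbb H''$ is defined over $\QQ$, its rank is at least $\varphi(N)$.
\end{proof}

\begin{prop}\label{P:lct}
Let $(F,B)$ be a projective klt pair of dimension $m\ge1$. Assume that $r\ge2$ and that $L\sim-r(K_F+B)$ is an ample Cartier divisor with $L^m\le d$. Set $Q=r^m(m+2)^{4m}d$. Then every effective $D\sim_\QQ L$ satisfies
$$\lct(F,B;D)>\frac1{Q\log_2Q}.$$
\end{prop}
\begin{proof}
Denote the threshold by $\theta$. We may assume $\theta<1$. Choose $v$ with $A(v)=\theta\,v(D)$.

Step 1. We replace $D$ by a Cartier divisor. With $\mathcal J$ as in (2.1.1), the number $h^0(\OO(jL)\otimes\mathcal J)$ is a polynomial of degree $m$ for $j\ge1$. So there is a non-zero section $h$ for some $1\le j\le m+1$. It satisfies
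$$A(v)/v(h)<\theta/(1-\theta).\eqno(2.4.1)$$
Set $M=m(m+3)/2$ and $b=M+j\le2M$. By (2.1.2), $|kL|$ is free and separates points for all $k\ge M$. Take general sections $u,u',w$ of $ML$, $(M+1)L$, $bL$ respectively, and set $t=hu/w$. Then $v(t)=v(h)$.

Let $\Omega$ be a rational $r$-canonical form with divisor $\dv u-\dv u'-rB$. Let $W$ be a smooth projective model of the field generated over $\mathbb C(F)$ by an $r$-th root $\omega$ of $\Omega$. Suppose that a divisor $E$ over $W$ restricts to $\rho v'$, with $v'$ a divisorial valuation of $F$. The ramification formula gives
$$\ord_E\omega+1=\rho\Big(A(v')+\frac{v'(u)-v'(u')}r\Big).$$
This is positive, because $r\ge2$ and $u'$ is general in a free system. So $\omega$ is holomorphic. By (2.4.1), the number $c$ of Lemma \ref{L:mon} is less than $\theta/(1-\theta)$. If $N$ is its denominator, then
$$1/\theta<N+1.\eqno(2.4.2)$$

Step 2. We choose the open set. General sections of $ML$ give a finite morphism $F\to\PP^m$. Its ramification divisor is $R\sim K_F+(m+1)ML$. Hence $r(R+B)$ is an effective member of $|(r(m+1)M-1)L|$. Therefore
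$$r(R+B)+\dv(uu'w)$$
is the divisor of a section $g$ of $aL$, where $2M\le a\le r(m+3)M$. Set $U=\{g\ne0\}$.

By purity, $U$ is \'etale over $\PP^m$. So $U$ is smooth, and $|aL|$ is an immersion on $U$. The morphism defined by $|aL|$ is finite and injective, and $U$ is the preimage of an affine chart. Thus $U$ is embedded in this chart as a closed subvariety.

The form $\Omega$ has no zeros or poles on $U$. We may therefore choose $W$ so that $t$ is a morphism and an open subset $W^\circ$ is finite \'etale of degree at most $r$ over $U$. Let $V=U\cap\{t=\lambda\}$ with $\lambda$ general. Lemma \ref{L:mon} and (2.2.1) give $\varphi(N)\le r\kappa(V)$.

Step 3. We claim
$$\kappa(V)\le bd\,(b+ma)^{m-1}.\eqno(2.4.3)$$
The closure $\bar V=\{hu=\lambda w\}$ is a reduced member of $|bL|$, so the claim is clear for $m=1$. Let $k=m-1\ge1$. Let $S$ be a resolution of a component of $\bar V$ which is an isomorphism over $V$. Adjunction for $(F,B+\bar V)$ has an effective different. It gives
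$$K_S\cdot L^{k-1}\le b\,(L^k\cdot S).$$

The Wronskians of $k+1$ sections of $aL$ are sections of $K_S+maL$, and they have no common zero on $V$. After blowing up outside $V$, the moving part $P$ of the system they span is free. By (2.1.3),
$$P^k\le(b+ma)^k(L^k\cdot S).$$

Write a general linear function on $V$ as $\ell/g$. Choose sections $y_1,\dots,y_k$ of $aL$ such that the $y_i/g$ are local coordinates at each of its critical points. These points are then isolated common zeros of the $k$ Wronskians of $(g,\ell,y_1,\dots,\hat y_i,\dots,y_k)$. So at most $P^k$ of them lie on $S$. Summing over the components proves (2.4.3).

Step 4. We have $b\le(m+2)^2$ and $b+ma\le rM(2M+1)\le r(m+2)^4$. Hence $\beta:=\varphi(N)\le Q/9$. If $N$ has $s$ prime factors, then $N/\varphi(N)\le s+1\le1+\log_2N$. Also $N\le2\varphi(N)^2$. Thus $N\le2\beta\log_2(2\beta)$, and $N+1\le Q\log_2Q$. Now use (2.4.2).
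\end{proof}

\begin{setup}\label{S:fol}{\bf Brief review on slopes and foliations.}
Let $X$ be a normal $\QQ$-factorial projective variety. A class $\gamma\in N_1(X)_{\mathbb R}$ is {\it movable} if it is non-negative on all effective divisors. Write $\deg_\gamma\mathcal E=c_1(\mathcal E)\cdot\gamma$. For a foliation $\FF\subset T_X$, set $K_\FF=-c_1(\FF)$, so that $c_1(T_X/\FF)=K_\FF-K_X$.

(2.5.1) (\cite{GKP}) Torsion free sheaves have Harder--Narasimhan filtrations with respect to $\gamma$. Reflexive tensor products of semistable sheaves are semistable.

(2.5.2) Let $\FF$ be a step of the Harder--Narasimhan filtration of $T_X$ all of whose slopes are positive. By (2.5.1), the bracket $\wedge^2\FF\to T_X/\FF$ vanishes, so $\FF$ is a foliation. Its leaves are algebraic, by \cite[Theorem 1.1]{CP} applied on a resolution.

(2.5.3) (\cite[\S 3]{AD2}) Let $\FF$ have algebraic leaves. Let $\mathcal U\to Z$ be the normalized family of their closures, with induced foliation $\FF_{\mathcal U}$. Then $e:\mathcal U\to X$ is birational, and $e^*K_\FF=K_{\FF_{\mathcal U}}+\Delta$ with $\Delta$ effective and exceptional.

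(2.5.4) (\cite[Theorem 3.4]{CP}, \cite[Proposition 4.1]{Dr}) Let $Y$ be smooth and projective, and let $\GG$ be the foliation given by a fibration of $Y$ with general fibre $F$. Let $\Gamma\ge0$ be a $\QQ$-divisor such that $(F,\Gamma|_F)$ is klt and $K_F+\Gamma|_F$ is $\QQ$-linearly equivalent to an effective divisor. Then $K_\GG+\Gamma$ is pseudo-effective.
\end{setup}

\begin{setup}\label{S:set}{\bf Set up for $X$.}
Let $(X,\Theta)$ and $r\ge2$ be as in Theorem \ref{Main}(1), and set $L=-r(K_X+\Theta)$. By \cite[Corollary 1.4.3]{BCHM}, we may pass to a crepant model and assume that $X$ is $\QQ$-factorial and that every exceptional divisor over $X$ has positive discrepancy for $(X,\Theta)$. By the base point free theorem, $L$ is the pull-back of an ample Cartier divisor under a birational morphism.

Movable classes are always normalized by $L\cdot\gamma=1$. We denote by $\mu_1\ge\dots\ge\mu_n$ the Harder--Narasimhan slopes of $T_X$, each repeated according to the rank of its graded piece. Note that $\sum\mu_i=-K_X\cdot\gamma\ge1/r$.

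Given a foliation $\FF$ with algebraic leaves, take a sufficiently high resolution $Y$ of $\mathcal U$, with morphisms $\pi:Y\to X$ and $f:Y\to Z$. Let $\GG$ be the foliation of $f$ and $F$ a general fibre. Then $K_\GG|_F\sim K_Y|_F\sim K_F$. Write
$$K_Y+B=\pi^*(K_X+\Theta),\qquad B=B^+-B^-.$$
Here $B^+$ is the strict transform of $\Theta$, the divisor $B^-\ge0$ is exceptional, and $rB$ is integral. If $\FF$ has rank $m$, we call $L^m\cdot F$ the {\it degree of its leaves}.
\end{setup}

The next lemma is due to Ou \cite{Ou}. We recall the argument in our situation.

\begin{lem}\label{L:nef}
For every movable $\gamma$, each torsion free quotient of $T_X$ has non-negative degree.
\end{lem}
\begin{proof}
Suppose $\mu_n<0$. Let $\FF$ be the step formed by all the positive slopes. It is non-zero, it has algebraic leaves, and $\deg_\gamma(T_X/\FF)<0$. Take a general $G\sim_\QQ L/r$ with small coefficients. Then (2.5.4) applies to $B^++\pi^*G$. Pushing down to $X$, we find that $K_\FF+\Theta+G\sim_\QQ c_1(T_X/\FF)$ is pseudo-effective. This is a contradiction.
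\end{proof}

\begin{lem}\label{L:deg}
Let $\FF$ be a step of rank $m$ of the Harder--Narasimhan filtration of $T_X$, with $\mu_m>0$. The case $\FF=T_X$ is allowed. Then the degree $d$ of its leaves satisfies
$$d<\frac3{\mu_1\cdots\mu_m}.$$
\end{lem}
\begin{proof}
We may work where $X$ is smooth and $\FF$ is a sub-bundle, since the complement has codimension at least two. Fix a large $k$. Let $\mathcal V_j\subset H^0(X,kL)\otimes\OO_X$ be the kernel of the map to jets of order $j-1$ along the leaves, with $\mathcal V_0$ the whole sheaf. Then
$$\mathcal V_j/\mathcal V_{j+1}\subset \mathrm{Sym}^j\FF^\vee\otimes\OO(kL).$$
The chain stabilizes at a subsheaf $\mathcal V_\infty$, whose fibre at a general point consists of the sections vanishing on the leaf. Its corank is therefore
$$\rho=dk^m/m!+o(k^m).$$
As a subsheaf of a trivial bundle, $\mathcal V_\infty$ has degree at most $0$. So $\bigoplus_j\mathcal V_j/\mathcal V_{j+1}$ has rank $\rho$ and non-negative degree.

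By (2.5.1), the slopes of $\bigoplus_j\mathrm{Sym}^j\FF^\vee\otimes\OO(kL)$, counted with multiplicity, are the numbers $k-\sum a_i\mu_i$ with $a\in\mathbb Z_{\ge0}^m$. Hence the $\rho$ smallest values of $\sum a_i\mu_i$ have mean at most $k$. As $y\to\infty$, the number of $a$ with $\sum a_i\mu_i\le y$ is asymptotic to $y^m/(m!\,\mu_1\cdots\mu_m)$, and the mean value over them is asymptotic to $my/(m+1)$. Letting $k\to\infty$, we get $d\,\mu_1\cdots\mu_m\le(1+1/m)^m<3$.
\end{proof}

\begin{thm}\label{Key}
Keep the notation of \ref{S:set}. Let $\FF$ be a foliation of rank $m$, $0<m<n$, with algebraic leaves of degree at most $d$. Set
$$Q=r^m(m+2)^{4m}d,\qquad \eta=\frac1{Q\log_2Q}.$$
Then there is a normalized movable class $\gamma'$ with $\deg_{\gamma'}(T_X/\FF)\ge\eta$.
\end{thm}
\begin{proof}
By duality it is enough to show that $\eta L-c_1(T_X/\FF)$ is not big. Suppose that it is. Let $H$ be a general very ample divisor on $Z$. For a small rational $\epsilon>0$ we can write
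$$\eta L-c_1(T_X/\FF)\sim_\QQ D=D_0+\epsilon\,\pi_*f^*H,\qquad D_0\ge0.$$
Define $\Gamma$ by
$$K_\GG+\Gamma=\pi^*(K_\FF+\Theta+D)\sim_\QQ-\Big(\frac1r-\eta\Big)\pi^*L,\qquad\pi_*\Gamma=\Theta+D.$$
Then $E:=(\Gamma-B)|_F\sim_\QQ\eta L|_F$. We first show that $(F,\Gamma|_F)$ is sub-klt.

By (2.5.3), the push-forward of $\Gamma$ to $\mathcal U$ is $\Delta+e^*(\Theta+D)$. This is at least the strict transform of $\Theta$. So the push-forward of $\Gamma-B$ to $\mathcal U$ is at least that of $B^-$.

Let $F\to\bar F$ be the birational morphism onto the ample model of $L|_F$. It factors through the corresponding fibre of $\mathcal U$, and $L$ descends to an ample Cartier divisor on $\bar F$. Denoting push-forwards to $\bar F$ by a bar, we get $\bar E\ge\bar B^-\ge0$. Now
$$L^{m-1}\cdot\bar E\le\eta d<1/r.$$
Since $r\bar B^-$ is integral, this forces $\bar B^-=0$. Thus $(\bar F,\bar B)$ is a klt pair with $L\sim-r(K_{\bar F}+\bar B)$. By Proposition \ref{P:lct}, $(\bar F,\bar B+\bar E)$ is klt. Its crepant pull-back is $(F,\Gamma|_F)$, which is therefore sub-klt.

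Take a general $G\sim_\QQ(1/r-\eta)L$ with small coefficients. Let $\Gamma'$ be the $f$-horizontal part of the positive part of $\Gamma+\pi^*G$. We may assume that it has simple normal crossings. Then (2.5.4) shows that $K_\GG+\Gamma'$ is pseudo-effective. The strict transform of $\pi_*f^*H$ is vertical, so $\pi_*\Gamma'\le\Theta+D_0+G$. Therefore
$$K_\FF+\Theta+D_0+G\sim_\QQ-\epsilon\,\pi_*f^*H$$
is pseudo-effective. This is impossible, as $\pi_*f^*H$ is effective and non-zero.
\end{proof}

\section{\bf Proof of the main theorem}
By Lemma \ref{L:deg}, it suffices to find one class $\gamma$ for which no slope of $T_X$ is too small. We construct it one rank at a time.

\begin{setup}\label{S:const}{\bf The constants.}
Set $c_0=1/r$. For $m\ge1$ define
$$d_m=\frac{3(4m)^m}{c_0\cdots c_{m-1}},\quad Q_m=r^m(m+2)^{4m}d_m,\quad c_m=\frac1{(m+1)^2Q_m\log_2Q_m}.$$
These numbers do not depend on $n$, and $c_m\le c_{m-1}/8$.

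For $0\le j\le n$, let $q_j(\gamma)$ be the infimum of the degrees of the torsion free quotients of $T_X$ of rank $n-j$. Thus $q_0\ge1/r$ and $q_n=0$. All $q_j$ and all $\mu_i$ are non-negative by Lemma \ref{L:nef}.
\end{setup}

\begin{lem}\label{L:gap}
Let $1\le m\le n$. Assume $q_j(\gamma)>c_j/2$ for all $j<m$, and $q_m(\gamma)<c_{m-1}/4$. Then

(i) the Harder--Narasimhan filtration of $T_X$ has a step $\FF$ of rank $m$;

(ii) $\mu_m\ge c_{m-1}/4$;

(iii) the leaves of $\FF$ are algebraic of degree less than $d_m$.
\end{lem}
\begin{proof}
Call $j$ a {\it break} if it is the rank of a step, including $0$ and $n$. Set $t_j=\mu_{j+1}+\dots+\mu_n$. Then $t_j\le q_j$, with equality at breaks.

Suppose that $m$ is not a break, and let $j$ be the largest break below $m$. Then $\mu_{j+1}=\dots=\mu_{m+1}\le t_m$. So
$$c_j/2<t_j\le(m-j+1)t_m<(m-j+1)c_{m-1}/4.$$
This contradicts $c_j\ge8^{m-1-j}c_{m-1}$, and (i) follows.

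For $i\le m$, let $j$ be the largest break below $i$. Then
$$\mu_i=\mu_{j+1}\ge\frac{t_j-t_m}{m-j}\ge\frac{c_j}{4(m-j)}.$$
For $i=m$ this gives (ii). For every $i\le m$ it gives $\mu_i\ge c_{i-1}/(4m)$. So (iii) follows from (2.5.2) and Lemma \ref{L:deg}.
\end{proof}

\begin{prop}\label{P:ind}
For each $0\le m\le n-1$ there is a normalized movable class $\gamma$ such that
$$q_j(\gamma)\ge\frac{m+2}{2m+2}\,c_j\qquad\text{for all }j\le m.$$
\end{prop}
\begin{proof}
For $m=0$ any class will do. Let $m\ge1$, and let $\gamma$ be a class obtained for $m-1$. If $q_m(\gamma)\ge c_{m-1}/4$, we keep $\gamma$.

Otherwise Lemma \ref{L:gap} provides a foliation $\FF$ of rank $m$. Theorem \ref{Key} gives $\gamma'$ with $\deg_{\gamma'}(T_X/\FF)\ge(m+1)^2c_m$. Set
$$\delta=\frac1{(m+1)^2},\qquad\gamma''=(1-\delta)\gamma+\delta\gamma'.$$
For $j<m$, Lemma \ref{L:nef} applied to $\gamma'$ gives
$$q_j(\gamma'')\ge(1-\delta)\frac{m+1}{2m}\,c_j=\frac{m+2}{2m+2}\,c_j.$$
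It remains to consider a torsion free quotient $\mathcal Q$ of $T_X$ of rank $n-m$.

Case 1. $\mathcal Q=T_X/\FF$. Then $\deg_{\gamma''}\mathcal Q\ge\delta\deg_{\gamma'}\mathcal Q\ge c_m$.

Case 2. $\mathcal Q\ne T_X/\FF$. Then $\FF$ has a non-zero image in $\mathcal Q$. The saturation $\mathcal I$ of this image has $\gamma$-degree at least $\mu_m$. The sheaf $\mathcal Q/\mathcal I$ has non-negative degree by Lemma \ref{L:nef}. Hence $\deg_\gamma\mathcal Q\ge c_{m-1}/4$, and
$$\deg_{\gamma''}\mathcal Q\ge(1-\delta)c_{m-1}/4\ge c_m.$$

So $\gamma''$ has the required property.
\end{proof}

\begin{lem}\label{L:num}
For all $m\ge1$, one has $Q_m\le r^{2^{m+5}}$.
\end{lem}
\begin{proof}
Set $x_m=-\log_r(c_0\cdots c_{m-1})$. Both $\log_r(m+2)$ and $\log_r(4m)$ are at most $m+1$. So
$$\log_rQ_m\le x_m+5m^2+6m+2.$$
It is therefore enough to prove
$$x_m\le2^{m+5}-(5m^2+19m+34).$$
This holds for $x_1=1$. Assume it for $m$. Then $\log_2Q_m\le2^{m+5}\log_2r\le r^{m+6}$, and $(m+1)^2\le r^{2m}$. Hence
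$$x_{m+1}\le2x_m+5m^2+9m+8\le2^{m+6}-(5m^2+29m+60).$$
Since $5(m+1)^2+19(m+1)+34=5m^2+29m+58$, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Take the class given by Proposition \ref{P:ind} for $m=n-1$. As $q_n=0$, Lemma \ref{L:gap} applies with $m=n$ and $\FF=T_X$. Together with Lemma \ref{L:num}, it gives
$$L^n<d_n\le Q_n\le r^{2^{n+5}}.$$
This is (1). Part (2) follows by taking $r=2$.
\end{proof}

\section{\bf Applications to Fano pairs}
In this section $(X,\Theta)$ is a projective klt pair of dimension $n$, and $L=-r(K_X+\Theta)$ is ample and Cartier, with $r\ge2$. We use the estimate $L^n<d_n$ just proved.

\begin{setup}{\bf Effective boundedness.}
Set $M=n(n+3)/2$. By (2.1.2), $|ML|$ defines a finite injective morphism. So $X$ is the normalization of a projective variety of degree
$$M^nL^n\le Q_n\le r^{2^{n+5}}.$$
This is an effective form of Batyrev's conjecture.
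\end{setup}

\begin{setup}{\bf Global log canonical thresholds.}
Apply Proposition \ref{P:lct} to $X$ itself, with $d=d_n$. Every effective $D\sim_\QQ L$ then satisfies
$$\lct(X,\Theta;D)>Q_n^{-2}\ge r^{-2^{n+6}}.$$
In particular, the $\alpha$-invariant of a Gorenstein canonical Fano $n$-fold is greater than $2^{-2^{n+6}}$.
\end{setup}

\begin{setup}{\bf The Fano index.}
Suppose $-(K_X+\Theta)\equiv qA$ for a $\QQ$-Cartier Weil divisor $A$. Then $L^{n-1}\cdot A$ is a positive integer, and so $rq\le L^n\le r^{2^{n+5}}$.
\end{setup}

\begin{setup}{\bf Summary and remarks.}
For $r\ge2$ we have shown
$$2^n-1\le\log_rV(n,r)\le2^{n+5}.$$
For $r=1$ and $n\ge2$, the number $\log_2V(n,1)$ lies between $2^{n-1}$ and $2^{n+5}$. Question \ref{Q}(2) remains open. The bound on the degree of the leaves is roughly squared at each stage, so any loss in small rank becomes a constant factor in the final exponent. An exact answer by this method would require sharp estimates at every stage.
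\end{setup}

\end{document}
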